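\documentclass{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}

\title{Fundamental Groups of Random Short Cycle Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Fill every cycle of length at most $d$ in an Erd\H{o}s-R\'enyi random graph with a disk, so that $d=3$ gives the $2$-skeleton of the clique complex. For every $d\geq3$ the fundamental group is shown to pass from aas infinite to aas trivial as $(np)^{d/2}/n$ crosses an explicit constant, within a window of polynomially small width. The range in which it is aas hyperbolic below this window is also determined. For $d=4$ the threshold is $np^2=\frac14$, which answers a question of Babson.
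\end{abstract}
\maketitle

\section{Introduction}
If $H$ is a graph and $d\geq3$ is an integer, write $K_d(H)$ for the complex obtained from $H$ by attaching one $2$-cell along each cycle of length at most $d$. Write $K_d(n,p)$ for this complex when $H$ is the random graph on $[n]=\{1,\ldots,n\}$ with edge probability $p$. An event holds aas if its probability tends to one as $n\to\infty$ with $d$ fixed. Consider the power series in $z$ without constant term which solve
\begin{equation}\label{system}
V_k=z\,\delta_{k,d-2}+\sum_{j=1}^{k+1}V_jV_{k-j}+V_{k+2}\qquad(-1\leq k\leq d-2)
\end{equation}
with $V_{d-1}=V_d=0$, and let $\zeta_d$ be the radius of convergence of $V_{d-2}$. For $d=3,4,6$ the system reduces to $z=V-V^3$, $z=V-V^2$ and $z=V-3V^2+V^3$, so $\zeta_3=2/\sqrt{27}$, $\zeta_4=1/4$ and $\zeta_6=4\sqrt6/9-1$.

\begin{theorem}\label{main}
For every $d\geq3$ there is $\eta>0$ for which the following holds. Let $\epsilon>0$, $p_n\geq n^{\epsilon-1}$, $z_n=(np_n)^{d/2}/n$ and $\Gamma_n=\pi_1(K_d(n,p_n))$.
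\begin{enumerate}
\item If $z_n\to0$ then $\Gamma_n$ is aas a nonelementary hyperbolic group.
\item If $z_n\leq(1-n^{-\eta})\zeta_d$ then $\Gamma_n$ aas has a nonelementary hyperbolic quotient, and so is infinite. If also $\liminf z_n>0$ then with probability bounded away from zero $\Gamma_n$ contains $\Z^2$, and so is not hyperbolic.
\item If $z_n\geq(1+n^{-\eta})\zeta_d$ then $\Gamma_n$ is aas trivial.
\end{enumerate}
\end{theorem}

For $d=3$ Babson \cite{B} proved that $\Gamma_n$ is aas hyperbolic and nontrivial if $n^{\epsilon-1/2}\leq p_n\leq n^{-\epsilon-1/3}$; see also Costa, Farber and Horak \cite{CFH}. Cohen Antonir, Peled, Shapira, Tyomkyn and Zhukovskii \cite{CPSTZ}, improving on Kahle \cite{K}, proved it aas trivial if $p_n\geq(1+\epsilon)n^{-1/3}$. Theorem \ref{main} extends Babson's theorem to every $d$ and locates the collapse up to a polynomially small error, which for $d=3$ means $np^3=\frac4{27}+O(n^{-\eta})$. It also shows that, outside the window, Babson's conclusion holds exactly when $z_n\to0$.

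The outline for (1) and (2) is that of Babson and of Babson, Hoffman and Kahle \cite{BHK} (BHK): classify sparse complexes, prove a local isoperimetric inequality, and pass from local to global. The classification needed here is

\begin{theorem}\label{wedge}
If $H$ is a finite connected graph in which every subgraph $H'$ with an edge has $\frac{f^0H'}{f^1H'}>\frac{d-2}{d}$, then $K_d(H)$ has the homotopy type of a wedge of circles, two spheres and real projective planes.
\end{theorem}

Here $f^i$ counts cells of dimension $i$. For $d=3$ this is the clique complex case of \cite[Theorem 1.2]{B}. Babson asks for the exponent at which $\pi_1(K_4(n,p))$ vanishes, and notes that his local reductions do not seem to extend easily to that case. They are replaced here by an argument with a shortest basis of cycles. The polynomial window requires two more ingredients. One is a count of maps on arbitrary surfaces, deduced in Section 3 from the planar enumeration of Bouttier and Guitter \cite{BG}. The other is a concave weighting of multiplicities in van Kampen diagrams. Part (3) follows the idea of Luria and Peled \cite{LP}, who filled cycles of Linial-Meshulam complexes with large disks by Janson's inequality.

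Note that $\pi_1(K_4(H))$ is the discrete fundamental group of $H$ in the sense of \cite{BKLW}. By Theorem \ref{main} it collapses for random graphs at $p=\frac1{2\sqrt n}$.

\section{Definitions}
Throughout, $C$ and the constants in $O(\cdot)$ depend only on $d$ and may change from line to line. Homology has $\F_2$ coefficients unless others are named. The area of a null-homotopic loop $\gamma$ is the least number of faces in a van Kampen diagram for it, and $|\gamma|$ is its length.

Let $E\subseteq H$ be finite graphs and let $X=K_d(H)/K_d(E)$ be obtained by collapsing $K_d(E)$ to a single vertex $*$. If $E$ is empty there is no $*$. The boundary of a face ($2$-cell) $F$ of $X$ runs once over each of its $|F|$ edges, and $1\leq|F|\leq d$.

A nonempty set $Z$ of faces is identified with the subcomplex it generates, and $Z-F$ is that subcomplex with the open cell $F$ removed. The degree of an edge is the number of faces of $Z$ containing it. Edges of degree one are \emph{free} and those of degree at least three are \emph{singular}. Call $Z$ \emph{closed} if it has no free edge, and \emph{strongly connected} if its faces are connected through shared edges. The \emph{core} of a complex is the union of its closed sets of faces. Removing faces through free edges collapses a complex onto the union of its core and a graph. Write $aZ$ for the number of free edges and set
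$$sZ=\sum_{e\text{ singular}}(\deg e-2),\qquad uZ=\sum_{F\in Z}(d-|F|),\qquad tZ=aZ+sZ+uZ+|\chi Z|+1.$$
Counting incidences of edges and faces gives
\begin{equation}\label{euler}
d\,f^0Z-(d-2)f^1Z=d\,\chi Z+aZ-sZ-uZ.
\end{equation}

\begin{definition}\label{adm}
Call $X$ admissible if every closed strongly connected $Z$ with $\chi Z\leq2$ has $sZ+uZ<d\,\chi Z$ when $*\notin Z$, and $sZ+uZ\leq d(\chi Z-1)$ when $*\in Z$.
\end{definition}

Note that every such $Z$ then has $\chi Z\geq1$.

\begin{theorem}\label{structure}(Related to BHK Lemma 4.1 and \cite[Theorem 2.1]{B})
If $X$ is admissible then it has a subcomplex $Y$, containing the $1$-skeleton, such that:
\begin{enumerate}
\item the boundary of every face of $X$ is null-homotopic in $Y$;
\item each component of $Y$ has the homotopy type of a wedge of circles and real projective planes, and every connected subcomplex of $Y$ has $\chi\leq1$;
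\item if $Q\subseteq Y$ is closed and strongly connected, then every loop $\gamma$ in $Q$ which is null-homotopic in $Y$ has area at most $2f^2Q\,|\gamma|$ in $Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
List the faces in order of increasing $|F|$, and keep a face if its boundary is not a sum of boundaries of faces kept earlier. Let $Y_0$ be the $1$-skeleton together with the kept faces. Then $H_2Y_0=0$ and $H_1Y_0=H_1X$. The boundary of any face $F$ bounds a unique chain of $Y_0$, and no face of that chain is longer than $F$.

\begin{lemma}\label{key}
If $Z\subseteq X$ is closed and strongly connected with $\chi Z\leq1$, then no nonzero $1$-cycle of singular edges of $Z$ bounds a chain in $Z\cap Y_0$.
\end{lemma}
\begin{proof}
If $*\in Z$ there are no singular edges. Otherwise $sZ+uZ<d$. Such a $1$-cycle is then a sum of cycles of $H$ of length at most $sZ$, and these bound faces. So the unique chain of $Y_0$ which it bounds uses only faces of length at most $sZ$. But every face of $Z$ has length at least $d-uZ>sZ$.
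\end{proof}

If $Y_0$ had a nonempty core, a strong component $Z$ of the core would have $\chi Z\leq1$. The sum of its faces would have a nonzero boundary made of singular edges, contrary to Lemma \ref{key}. So every subcomplex of $Y_0$ collapses to a graph.

For a face $F\notin Y_0$ let $Z_F$ be the unique nonzero $2$-cycle in $Y_0\cup F$. It is closed and strongly connected, and $\pi_1(Z_F-F)$ is free of rank $2-\chi Z_F$. Call $F$ \emph{essential} if $\partial F$ is not null-homotopic in $Y_0$. In that case $\chi Z_F=1$ and $H_1Z_F=\F_2$. Choose a maximal family of essential faces $F_1,\ldots,F_k$ for which the $Z_i=Z_{F_i}$ have no face in common pairwise. Put $Y=Y_0\cup F_1\cup\cdots\cup F_k$, and let the $1$-cycle $\alpha_i$ generate $H_1Z_i$.

\begin{lemma}\label{indep}
The $\alpha_i$ are linearly independent in $H_1X$.
\end{lemma}
\begin{proof}
Let $I$ be a minimal dependent set, with $\sum_I\alpha_i=\partial B$ for a chain $B$ of $Y_0$. After changing the representatives $\alpha_i$, the chain $B$ has no face in any $Z_i$ with $i\in I$. Restricting to a strong component and using the minimality of $I$, we may take $Z=B\cup\bigcup_IZ_i$ to be strongly connected. It is closed, $\dim H_2Z=|I|$ and $\dim H_1Z\geq|I|-1$, so $\chi Z\leq2$. An edge lying in exactly $j\geq1$ of these $\alpha_i$ has degree at least $2j$ in $Z$, and at least $3$ if $j=1$. Hence these edges are singular and $sZ\geq\sum_I|\alpha_i|$.

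Suppose $I=\{i\}$. The free group $\pi_1(Z-F_i)$ has rank $2-\chi Z$ and is nontrivial, so $\chi Z=1$. This contradicts Lemma \ref{key}. Thus each $\alpha_i$ is nonzero in $H_1X$.

Next, every cycle of length at most $d$ in $Z_i$ bounds a face of $X$. This is clear if $*\notin Z_i$. If $*\in Z_i$ then $sZ_i=uZ_i=0$, so $Z_i$ is a closed connected surface with perhaps some vertices identified, and this surface lifts to $K_d(H)$. It is not a sphere since $F_i$ is essential. As $\chi Z_i=1$, no vertices are identified, so cycles of $Z_i$ lift to cycles of $H$.

It follows that $|\alpha_i|>d$ for all $i$. If $|I|\geq2$ then $sZ>2d$, contrary to admissibility.
\end{proof}

For a connected subcomplex $Z\subseteq Y$, the $Z_i$ contained in $Z$ form a basis of $H_2Z$, and their $\alpha_i$ are independent in $H_1Z$. So $\chi Z\leq1$.

\begin{lemma}\label{planes}
Every closed strongly connected $Q\subseteq Y$ is a union of some of the $Z_i$, and its singular edges form a forest. Contracting the trees of this forest turns these $Z_i$ into projective planes, joined at vertices in a treelike pattern.
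\end{lemma}
\begin{proof}
Assume first that $Z_i\subseteq Q$ whenever $F_i\in Q$. Since $\chi Q=1$, the corresponding $\alpha_i$ span $H_1Q$, which therefore injects into $H_1X$. A cycle of singular edges would avoid $*$ and have length less than $d$, so it would bound a chain in $Q$. Adding suitable $Z_i$ would move this chain into $Q\cap Y_0$, contrary to Lemma \ref{key}. So the singular edges form a forest.

After its trees are contracted every edge has degree two. The result consists of closed connected surfaces with some vertices identified. These surfaces are the minimal $2$-cycles, that is, the $Z_i$. None is a sphere, because the $F_i$ are essential. So $Q$ has the homotopy type of a wedge of these surfaces and some circles, and $\chi Q=1$ forces projective planes and no circles.

The assumption holds for the strong components of the core of $Y$. In these, the faces of each $Z_i$ are connected through edges of degree two. A closed $Q$ which contains one face of $Z_i$ therefore contains them all, so the assumption holds for every $Q$.
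\end{proof}

Collapse $Y$ onto its core and a graph, and contract the forests. The result is a graph with projective planes attached at vertices. This proves (2), and shows that $\pi_1Q$ is a free factor of the fundamental group of its component of $Y$. Contracting a forest preserves areas and does not increase lengths. After contraction the universal cover of $Q$ is a tree of spheres, each with at most $2f^2Q$ faces. A closed walk $\gamma$ in it splits into at most $|\gamma|$ simple cycles, each lying in one sphere. This proves (3).

For (1), let $F\notin Y$ be essential. Then $Z_F$ shares a face with some $Z_i$. The union $Z=Z_F\cup Z_i$ is closed and strongly connected, and $\chi Z\leq2$ since $Z-F\subseteq Y$. The shared faces form a chain of $Y_0$ whose boundary is nonzero and consists of singular edges of $Z$. By Lemma \ref{key}, $\chi Z=2$. So $Z-F$ has Euler characteristic one and core $Z_i$, and $\pi_1(Z-F)=\Z/2\Z$. Since $\partial F$ is null-homologous in $Z-F$, it is null-homotopic there.
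\end{proof}

\smallskip\noindent{\it Proof of Theorem \ref{wedge}:}
Take $E$ empty. By \eqref{euler} the complex $K_d(H)$ is admissible. By Theorem \ref{structure} it is obtained from a wedge of circles and projective planes by attaching $2$-cells along null-homotopic loops.
\hfill$\square$\medskip

\section{counting maps}
Write $\zeta=\zeta_d$ and $r=\lfloor d/2\rfloor+1$.

\begin{definition}
A map $M$ is a finite graph, with loops and multiple edges allowed, cellularly embedded in a closed surface which need not be connected or orientable. Some faces of positive degree, at least one in each component, are designated as holes. The other faces are plain and have degree $d$. Write $fM$ for the number of plain faces, and $tM$ for the sum of the degrees of the holes and the Euler genera of the components.

A patch is an open disk which is a union of vertices, open edges and open plain faces. Its perimeter is the length of its boundary walk. A patch is bad if it contains an edge and has perimeter at most $d$. A map with no bad patch is reduced.
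\end{definition}

\begin{theorem}\label{count}
At most $(f+t+1)^{Ct}\zeta^{-f}$ reduced maps have $fM=f$ and $tM\leq t$.
\end{theorem}

Call a family of maps \emph{tame} if it satisfies a bound of this form. A map has $O(f+t)$ edges, so marking $O(t)$ vertices, edges, sides or corners costs a factor $(f+t+1)^{O(t)}$. Hence a family is tame if each member can be recovered from $O(t)$ marks and $O(t)$ members of tame families, whose parameters add up to $f+O(t)$ and $O(t)$.

Call a connected planar map \emph{irreducible} if its holes have degree greater than $d$ and every cycle of length at most $d$ bounds a plain face.

\begin{lemma}\label{planar}
Irreducible maps are tame. For every large $x$ there is $f\in[x,2x]$ such that at least $f^{-3}\zeta^{-f}$ irreducible maps have $f$ plain faces and a single rooted hole of degree $2r$.
\end{lemma}
\begin{proof}
Let $\Phi_m$ be the generating function of irreducible maps rooted on a hole of degree $m$, with weight $z$ for each plain face and $x_j$ for each other hole of degree $j$. Put $\Lambda=y+V_{-1}+(1+V_0)/y$. Bouttier and Guitter \cite[Sections 3 and 5]{BG} prove that
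$$\partial\Phi_m/\partial z=[y^d]\Lambda^m,$$
where the $V_k$ solve \eqref{system} with $V_k=\sum_{j>d}x_j[y^{-k-1}]\Lambda^{j-1}$ for $k=d-1,d$.

First let all $x_j=0$. For odd $d$ no $V_k$ with $k\leq d-2$ vanishes, and for even $d$ those with odd index vanish. The nonzero $V_k$ satisfy an irreducible nonlinear polynomial system with nonnegative coefficients. By the Drmota-Lalley-Woods theorem \cite[VII.6]{FS} they all have radius of convergence $\zeta$, are finite there, and have coefficients of order $f^{-3/2}\zeta^{-f}$ along an arithmetic progression. Now $\partial\Phi_{2r}/\partial z$ is $2rV_{-1}$ for odd $d$ and $2r(1+V_0)$ for even $d$. This gives the second claim.

Let $z=(1-\tau)\zeta$ with $0<\tau\leq\frac12$, and let $J$ be the Jacobian of the right side of \eqref{system} at the solution $V(z)$. For odd $d$ it is irreducible. For even $d$ it has two irreducible blocks, on the odd and the even indices, and the shift $k\mapsto k+1$ identifies them. Differentiating \eqref{system} shows that $V'-JV'$ is nonnegative and nonzero, so $J$ has spectral radius less than one. The entries of $w=(I-J)^{-1}\mathbf1$ are algebraic in $z$, so they lie between $1$ and $\tau^{-C}$.

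Let $\sigma$ be a high power of $\tau$. At $V+\sigma w$ the right side of \eqref{system} equals
$$V+\sigma w-\sigma\mathbf1+O(\sigma^2|w|^2)\leq V+\sigma w-\tfrac\sigma2\mathbf1.$$
Now take $x_j=\xi^j$, with $\xi$ a still higher power of $\tau$. This adds only $O(\xi)\leq\sigma/2$ to the right side. By iteration from zero, the solution with these weights is at most $V+\sigma w=O(1)$. So $\partial\Phi_m/\partial z\leq C^m$, and for $f\geq1$ at most $C^t\xi^{-t}z^{-f}$ irreducible maps have $fM=f$ and $tM\leq t$. Take $\tau=1/(f+1)$. Maps with $f=0$ have at most $t$ edges and are trivially tame.
\end{proof}

The reduction to Lemma \ref{planar} cuts and sews along leftmost geodesics, a technique taken from \cite{BG} and \cite{Be}. Given a nonempty set $A$ of vertices of a connected map, the \emph{height} of a vertex is its distance from $A$. A \emph{seam} is a descending path with a chosen side, such that its first and last edges border holes and no descending edge leaves any of its inner vertices on the chosen side. A seam is determined by $A$, its first edge, its side and its length.

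\begin{lemma}\label{seam}
A bad patch of least perimeter contains no edge of a seam.
\end{lemma}
\begin{proof}
Suppose the patch $\Delta$ contains an edge of a seam, and let $v$ be the top of the highest such edge. Then $v$ is an inner vertex of the seam, and neither $v$ nor the preceding edge is in $\Delta$. Follow the seam from $v$ to the next vertex $w\notin\Delta$. This path $\tau$ divides $\Delta$ into a patch $\Delta_1$ on the chosen side and a patch $\Delta_2$.

The boundary of $\Delta_1$ consists of $\tau$ and a walk from $v$ to $w$. The first edge of that walk either leaves $v$ on the chosen side or is the preceding edge of the seam, so it does not descend. The walk is therefore longer than $\tau$. Hence $\Delta_2$ has smaller perimeter than $\Delta$. That perimeter is less than $d$, so $\Delta_2$ contains an edge and is bad, a contradiction.
\end{proof}

\begin{lemma}\label{annuli}
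Connected reduced planar maps with two holes are tame.
\end{lemma}
\begin{proof}
Add a pendant edge inside each hole, with free ends $v$ and $v'$, and take $A=\{v\}$. Descending from $v'$ by the leftmost descending edge at each step gives a seam ending at $v$. Let $\mathcal A$ be the set of these maps with given $f$, given seam length and $tM\leq t$.

Slit $d+1$ members of $\mathcal A$ along their seams and glue the sheets cyclically to form a sphere. Heights are preserved, and the $d+1$ lines of gluing are seams. By Lemma \ref{seam} the result is reduced, since a patch containing no edge of these seams lies in one sheet. Delete $v$, $v'$ and their edges, which leaves two holes of degree greater than $d$. A cycle separating these holes meets all $d+1$ seams, which are now disjoint. Any other cycle bounds a patch. So the map is irreducible.

The sheets are recovered from the positions of the deleted edges. By Lemma \ref{planar}, $|\mathcal A|^{d+1}\leq(f+t+1)^{Ct}\zeta^{-(d+1)f}$. Take roots and sum over the seam length.
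\end{proof}

\begin{lemma}\label{spheres}
Connected reduced planar maps are tame.
\end{lemma}
\begin{proof}
Regard one hole as the outside. Call a cycle a \emph{neck} if it has length at most $d$ and has holes on both sides. Any other cycle of length at most $d$ bounds a plain face. Choose a maximal family of necks whose interiors are pairwise nested or disjoint. The members enclosing a given set of holes form a chain, and there are $O(t)$ such chains. Cut along the first and last member of each chain, and cap the cuts with new holes. This gives $O(t)$ pieces whose holes have total degree $O(t)$.

A piece between the two ends of a chain is covered by Lemma \ref{annuli}. In any other piece a neck crosses no member of the family, so it belongs to the family and bounds a new hole. Destroy these necks one at a time, each by deleting an edge and declaring the merged face a hole. Then add a pendant path of length $d$ inside every hole. The piece is now irreducible, and all these operations are undone with $O(t)$ marks.
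\end{proof}

\smallskip\noindent{\it Proof of Theorem \ref{count}:}
There are at most $t$ components. By Lemma \ref{spheres} it suffices to give an operation on connected reduced maps of positive Euler genus with four properties. It lowers the genus, keeps the map reduced, changes $f$ and $t$ by $O(1)$, and can be undone with $O(1)$ marks.

Let $\gamma$ be a shortest cycle which is nonzero in the first homology of the surface, and let $\ell$ be its length. It does not separate the surface. If $\ell\leq5$, cut along $\gamma$ and cap with holes.

Otherwise measure heights from a vertex $v$ of $\gamma$. Closed walks shorter than $\ell$ are null-homologous. So $\gamma$ consists of two descending paths $\alpha$ and $\beta$ of length $\lfloor\ell/2\rfloor$ ending at $v$, together with one edge joining their tops if $\ell$ is odd. Name the two sides of the arc $\gamma-v$ left and right. Keep the first edges of $\alpha$ and $\beta$. Reroute the rest of $\alpha$ so that no descending edge leaves an inner vertex on the left, and the rest of $\beta$ so that none leaves on the right. This changes $\gamma$ by closed walks shorter than $\ell$. So its homology class and length are unchanged, and by minimality it is still a simple cycle.

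Cut along $\gamma$. Glue the left bank of $\alpha$ to the left bank of $\beta$, and the right bank to the right bank, matching heights. If $\ell$ is odd, two loops remain and are capped with holes. Each boundary circle has been zipped shut, so the Euler genus drops by two if $\gamma$ is two sided and by one otherwise. Declare the faces along the first and last edges of the two lines of gluing to be holes. The old heights are the distances from the images of $v$, and both lines are seams. So the new map is reduced by Lemma \ref{seam}, and the seams, and with them the old map, are recovered from $O(1)$ marks.
\hfill$\square$\medskip

\section{fundamental groups}
Write $G$ for the random graph, $p=p_n$ and $z=z_n$. Note that
\begin{equation}\label{weight}
n^vp^e=n^{\phi/d}z^{2e/d}\qquad\text{where }\phi=dv-(d-2)e.
\end{equation}
Through Lemma \ref{pi2} assume $z\leq(1-n^{-\eta})\zeta$. Positive constants $\delta$, $\beta$ and $\eta$ are chosen in this order, each sufficiently small in terms of $d$ and the previous ones. Put $N=n^\beta$.

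\begin{definition}
Let $E$ be a graph whose vertices lie in $[n]$. A labelled map over $E$ is a nonempty map with vertices labelled from $[n]$, such that:
\begin{enumerate}
\item every edge is sent to an edge of the complete graph which is not in $E$;
\item a vertex on no hole has a label which is used only once and is not in $E$;
\item an edge on no hole has an image which is used only once.
\end{enumerate}
It is present if its image lies in $G$. Put $\phi M=dv-(d-2)e$, where $v$ is the number of labels used outside $E$ and $e$ is the number of image edges.
\end{definition}

Note that $e\geq1$ and $|2e-d\,fM|\leq tM$, and that $\phi M\leq C\,tM$ by Euler's formula. Suppose that any $e$ edges outside $E$ are all present with probability at most $p^e$. At most $t$ vertices lie on holes. So by Theorem \ref{count} and \eqref{weight}, the expected number of present reduced labelled maps with given $f,t,\phi,e$ is at most
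\begin{equation}\label{moment}
(f+t+1+f^0E)^{Ct}\,n^{\phi/d}\,\zeta^{-f}z^{2e/d},
\qquad\text{and}\qquad \zeta^{-f}z^{2e/d}\leq C^t\exp(-fn^{-\eta}).
\end{equation}

Tori have $\phi=0$ and may be present, so they have to be collapsed before hyperbolicity can be proved. Let $t_0$ be a large constant depending only on $d$. Call a present reduced labelled map over the empty graph \emph{exceptional} if $\phi M\leq0$ and $tM\leq t_0$. Let $E_0$ be the union of the images of the exceptional maps. Summing \eqref{moment} and using Markov's inequality shows that aas $f^0E_0\leq n^{C\eta}$, and that $E_0$ is aas empty if $z\to0$.

\begin{definition}\label{seed}
Fix a graph $T$, not depending on $n$, and an ordering of its copies in the complete graph. A seed is one of the following subgraphs $E$ of $G$:
\begin{enumerate}
\item $E_0$;
\item $E_0\cup\Theta$, where $\Theta$ is the first copy of $T$ in $G$ which is disjoint from $E_0$;
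\item the union of the first copy $\Theta$ of $T$ in $G$ and the images of the exceptional maps disjoint from $\Theta$.
\end{enumerate}
If there is no such copy, $\Theta$ is empty.
\end{definition}

A seed meets the image of every exceptional map and aas has at most $n^{C\eta}$ vertices. The event that $E$ and $\Theta$ take given values says that $E$ is present and that certain other subgraphs are absent. By Harris's inequality, \eqref{moment} therefore holds conditionally on $E$. Fix a seed $E$ and write $X=K_d(G)/K_d(E)$.

\begin{lemma}\label{sparse}
There is $W=n^{C\eta}$ such that aas every present labelled map $M$ over $E$ with at most $dN$ edges has
$$\phi M\geq-\delta\,tM\qquad\text{and}\qquad fM\leq W\,tM.$$
Moreover, erasing some vertices and edges of $M$ gives a reduced labelled map $M'$ with $\phi M'\leq\phi M$ and $tM'\leq C\,tM$.
\end{lemma}
\begin{proof}
By \eqref{moment}, the expected number of reduced maps of this size with $\phi<-\delta t$ is at most $\sum_{t\geq1}(N^Cn^{-\delta/d})^t$. The expected number with $f>n^{2\eta}t$ is at most $\sum_{t\geq1}(n^C\exp(-n^\eta))^t$. Both sums tend to zero, so assume that there are no such maps.

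If $M$ has a bad patch of perimeter $k$, erase its vertices and edges. Make it a plain face if $k=d$ and a hole otherwise. By Euler's formula this lowers $\phi$ by $d-k$, and it raises $t$ by at most $d(d-k)$. Repeating gives a reduced $M'$ with $\phi M'=\phi M-j$ and $tM'\leq tM+dj$ for some $j\geq0$. From $\phi M'\geq-\delta\,tM'$ and $\delta\leq\frac1{2d}$ we get
$$\phi M\geq-\delta\,tM+j/2.$$
This proves the first inequality. It also gives $j\leq C\,tM$, and hence $tM'\leq C\,tM$.

The map $M'$ has at most $Cn^{2\eta}tM$ faces. Each is a hole of $M$ or a patch of $M$ with perimeter at most $d$. It remains to bound the number $P$ of faces in such a patch.

Cut the patch out and cap it with a hole, which gives a present labelled map with $\phi\leq C$. Put $k=\lceil\log n\rceil$. Choose $k$ faces with no edge on the hole, declare them holes too, and reduce as above. The result is a reduced present labelled map with $t\leq Ck$, $f\leq n^{3\eta}$ and $\phi\leq C$. By \eqref{moment} and Markov's inequality there are aas at most $n^{C+C\eta k}$ such maps in all. The chosen faces are determined by the resulting map and a subset of its holes. So if $P\geq d+k$ then $\binom{P-d}k\leq2^{Ck}n^{C+C\eta k}$. Hence $P\leq n^{C\eta}$.
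\end{proof}

\begin{lemma}\label{sub}
Aas every strongly connected $Z\subseteq X$ with $f^2Z\leq N$ and $\chi Z\leq2$ has
$$tZ\leq C(aZ+1),\qquad f^2Z\leq CW(aZ+1),\qquad sZ\leq\tfrac65aZ\ \text{ if }aZ>20d.$$
If $Z$ is closed then it also satisfies the inequality in Definition \ref{adm}.
\end{lemma}
\begin{proof}
Write $t=tZ$. The faces of $Z$ with $|F|=d$ are $d$-cycles of $G$ with no edge in $E$. Glue them along those edges of degree two in $Z$ which they share, and cap the boundary with holes. Add each remaining edge of $Z$ as a separate sphere with one edge and one hole. Call the result $\Sigma$.

The holes of $\Sigma$ have total degree $O(t)$, and there are $O(t)$ components since $Z$ is strongly connected. The graph of $\Sigma$ maps onto that of $Z$, and the numbers of edges and of faces differ by $O(t)$. Comparing Euler characteristics shows that the Euler genus of $\Sigma$ and the difference $f^0\Sigma-f^0Z$ are both $O(t)$. So only $O(t)$ vertices of $\Sigma$ map to $*$ or share their image with another vertex. Declare a face at each of these to be a hole, and one more face if there is still no hole.

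This gives a present labelled map $M$ with $tM\leq Ct$ and $f^2Z\leq fM+Ct$. By \eqref{euler},
$$\phi M=d(\chi Z-\iota)+aZ-sZ-uZ,$$
where $\iota=1$ if $*\in Z$ and $\iota=0$ otherwise. For small $\delta$ Lemma \ref{sparse} gives $\phi M\geq-t/100$, and hence
$$0.99\,\bigl(sZ+uZ+\max(0,-\chi Z)\bigr)\leq1.01\,aZ+2d+1.$$
The three inequalities follow from this and from $fM\leq W\,tM$.

If $Z$ is closed then $tM\leq C$. For small $\delta$ the integer $\phi M\geq-\delta\,tM$ is therefore nonnegative. This is the required inequality when $*\in Z$. If $*\notin Z$ and $\phi M=0$, then for $t_0$ large the map $M'$ of Lemma \ref{sparse} is exceptional and disjoint from $E$, which is impossible.
\end{proof}

The next proof uses level sets of multiplicities, as in BHK Section 5 and Ollivier \cite{O}. The concave weights are needed because Lemma \ref{sub} gives only $s\leq\frac65a$, and not $s<a$.

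\begin{lemma}\label{local}
Aas every loop $\gamma$ in $X$ of area $A\leq N/(2d)$ has $A\leq N^{1/3}|\gamma|$.
\end{lemma}
\begin{proof}
Write $\ell=|\gamma|$ and assume $\ell\leq A$. Let $H$ consist of $E$ and the at most $dA$ edges used by a minimal diagram. A strongly connected $Z\subseteq K_d(H)/K_d(E)$ with $\chi Z\leq2$ has at most $dA+1\leq N$ faces, so Lemma \ref{sub} applies to it. In particular this complex is admissible. Let $Y$ be given by Theorem \ref{structure}, and let $D$ be a minimal diagram for $\gamma$ in $Y$.

Write $m(F)$ for the number of faces of $D$ lying over $F$, and $\ell_e$ for the number of times $\gamma$ traverses the edge $e$. A minimal diagram has no cancelling pair of faces, so for every edge $e$ of a face $F$,
\begin{equation}\label{triangle}
m(F)\leq\ell_e+\sum_{F'\ni e,\ F'\neq F}m(F').
\end{equation}
A \emph{piece} of level $i\geq1$ is a strong component of $\{F:m(F)\geq i\}$. Two pieces which share an edge are nested. Call a piece $Z$ \emph{small} if $aZ\leq20d$. Let $Z_1,Z_2,\ldots$ be the maximal small pieces, and let $i_j$ be the least level at which $Z_j$ is a piece. Define $m'=i_j-1$ on $Z_j$ and $m'=m$ elsewhere.

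A face outside $Z_j$ which shares an edge with it has $m'=m<i_j$. So at an edge of $Z_j$, either the two largest values of $m'$ are equal, or only the largest value has been lowered. Thus $m'$ also satisfies \eqref{triangle}. Its pieces are the pieces of $m$ contained in no $Z_j$, and none of these is small.

Let $a_i$, $s_i$ and $f_i$ be the values of $a$, $s$ and $f^2$ on $\{m'\geq i\}$. By Lemma \ref{sub}, $s_i\leq\frac65a_i$ and $f_i\leq CWa_i$. Put $w_i=i^{3/4}-(i-1)^{3/4}$. Consider an edge $e$ whose faces have values $m_1\geq m_2\geq\cdots$ under $m'$. It contributes $m_1^{3/4}-m_2^{3/4}$ to $\sum w_ia_i$, and $\sum_{k\geq3}m_k^{3/4}$ to $\sum w_is_i$. By \eqref{triangle} and concavity,
$$m_1^{3/4}-m_2^{3/4}\leq\ell_e+\tfrac34\sum_{k\geq3}m_k^{3/4}.$$
Summing over edges gives $\sum w_ia_i\leq\ell+\frac9{10}\sum w_ia_i$. Therefore
\begin{equation}\label{concave}
\sum_Fm'(F)\leq\Bigl(\sum_Fm'(F)^{3/4}\Bigr)^{4/3}=\Bigl(\sum_iw_if_i\Bigr)^{4/3}\leq(CW\ell)^{4/3}.
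\end{equation}

It remains to bound $m$ on each $Z_j$. By Lemma \ref{sub}, $sZ_j\leq C$ and $f^2Z_j\leq CW$. Put
$$b_e=\ell_e+\sum_{F\ni e,\ F\notin Z_j}m(F)\qquad\text{and}\qquad B_j=\sum_{e\in Z_j}b_e.$$
Collapse $Z_j$ to its core one face at a time. Let $\mu$ be the largest value of $m$ on the faces removed so far. If $F$ is removed through the edge $e$, then \eqref{triangle} gives $m(F)\leq b_e+(\deg e-1)\mu$. Each edge is used at most once, so every removed face has $m(F)\leq2^{sZ_j}B_j\leq CB_j$.

Let $Q$ be a strong component of the core of $Z_j$. By the last bound, the faces of $D$ over $Q$ have at most $CB_j$ sides which meet $\partial D$ or a face not over $Q$. Take a maximal set of faces over $Q$ which is connected through edges of $D$. Its outer boundary consists of such sides, lies over $Q$, and bounds a subdiagram containing the set. That subdiagram is minimal, so Theorem \ref{structure}(3) bounds its area by $2f^2Q$ times its boundary length. Hence $\sum_{F\in Q}m(F)\leq CB_jf^2Q$, and altogether $\sum_{F\in Z_j}m(F)\leq CWB_j$.

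Since $\sum_jB_j\leq\ell+d\sum_Fm'(F)$, inequality \eqref{concave} gives $A\leq\sum_Fm(F)\leq W^3\ell^{4/3}$. Thus $A\leq W^{9/4}A^{1/4}\ell\leq N^{1/3}\ell$, provided $\eta$ is small enough that $W^{27}\leq N$.
\end{proof}

Gromov's local to global principle (\cite[6.8.M]{G}, BHK Theorem 3.11) is used in the following form. If $\lambda\geq1$ and every loop $\gamma$ of area at most $C\lambda^2$ has area at most $\lambda|\gamma|$, then every null-homotopic loop $\gamma$ has area at most $C\lambda|\gamma|$. It is stated in BHK for finite simplicial complexes. It applies to $X$ because barycentric subdivision changes lengths and areas by factors depending only on $d$. By Lemma \ref{local} we may aas take $\lambda=N^{1/3}$. In particular $\pi_1X$ is aas hyperbolic.

\begin{lemma}\label{pi2}(Related to the asphericity argument of Costa and Farber \cite{CF})
Aas the boundary map
$$\partial:H_2(X;\Q)=H_2(K_d(G),K_d(E);\Q)\to H_1(K_d(E);\Q)$$
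vanishes on every class represented by a sphere in $X$.
\end{lemma}
\begin{proof}
A rational $2$-cycle with at most $N$ faces is a sum of $2$-cycles with minimal support. Such a support $Z$ is closed and strongly connected with $\chi Z\leq2$. If $*\notin Z$ then its faces have no edge in $E$. If $*\in Z$ then $uZ\leq d$ by Lemma \ref{sub}, so its faces contain at most $d$ edges of $E$ in all. In both cases the boundary is a combination of cycles of $E$ of length at most $d$. So $\partial$ vanishes on all $2$-cycles with at most $N$ faces.

Suppose the lemma fails. Among simplicial maps from triangulated spheres to the second barycentric subdivision of $X$ on which $\partial$ is nonzero, choose one with the least number $A$ of triangles. Then $A>N$. By Miller's separator theorem \cite{M}, the sphere has a simple cycle of length $O(\sqrt A)$ with at most $2A/3$ triangles on each side. By the isoperimetric inequality above, its image bounds a triangulated disk with $O(N^{1/3}\sqrt A)<A/3$ triangles. Capping each side with this disk gives two smaller spheres whose classes add up to the original one. This contradicts minimality.
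\end{proof}

The remaining two lemmas concern the other side of the window.

\begin{lemma}\label{fill}(Related to \cite{LP})
If $z\geq(1+n^{-\eta})\zeta$ then aas every cycle of length $2r$ in $G$ is null-homotopic in $K_d(G)$.
\end{lemma}
\begin{proof}
By Lemma \ref{planar} choose $f\in[n^{2\eta},2n^{2\eta}]$ so that the set $\mathcal D$ of irreducible maps with $f$ plain faces and one rooted hole of degree $2r$ has at least $f^{-3}\zeta^{-f}$ members. Regard them as disks. In such a disk every cycle is a plain face or has length at least $2r$; for even $d$ this uses that the disk is bipartite. Since $f>2$, the boundary is a simple cycle. It is also isometrically embedded, because a shortcut would divide the disk into two single faces.

Let $P$ be the plane graph formed by an outer $2r$-cycle $B$ and an inner $2r$-cycle, with corresponding vertices joined by paths of length $r-1$. It has girth $2r$. Its inner faces are bounded by $2r$-cycles $B_0,\ldots,B_{2r}$, each of which meets $B$ in at most one edge. A \emph{shape} $D$ is obtained by inserting a member $D_i$ of $\mathcal D$ into each $B_i$. It is a simple graph in which every $B_i$ is isometrically embedded.

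A shape has only $O(1)$ cycles of length $d$ which are not faces. Indeed, such a cycle consists of edges of $P$ and arcs across the disks $D_i$. Each arc, closed up by a shortest path along $B_i$, gives a cycle of length at most $d$ in $D_i$. So it runs along one of the $O(1)$ faces which have an edge in $P$.

Fix distinct labels from $[n]$ for the vertices of $B$. A \emph{filling} is a shape with an injective extension of this labelling. It is present if all of its edges outside $B$ are in $G$. By Janson's inequality \cite[Theorem 2.14]{JLR}, the probability that no filling is present is at most $\exp(-1/(2\rho))$, where $\rho$ is the expectation of $p^{-e}\mathbf1_{e>0}$ and $e$ is the number of edges outside $B$ common to two independent uniform fillings. Hence
\begin{equation}\label{rho}
\rho\leq2\sum_H\left(\frac{\nu(H)}{|\mathcal D|^{2r+1}}\right)^2\frac1{n^vp^e}.
\end{equation}
Here $H$ runs over the isomorphism types, relative to the vertices of $B$, of nonempty sets of edges outside $B$. The type $H$ has $e$ edges and $v$ vertices outside $B$, and $\nu(H)$ counts the shapes together with an embedding of $H$.

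Consider $H$ embedded in a shape and put $\phi=dv-(d-2)e$. Write $\phi=\phi_P+\sum_i\phi_i$, where $\phi_P$ accounts for the vertices and edges of $H$ on $P$, and $\phi_i$ for those strictly inside $B_i$. Let $J$ be either $B\cup(H\cap P)$ or $B_i\cup(H\cap D_i)$. If $J$ has $c$ components, Euler's formula shows that the corresponding term is
$$d(c-1)+\sum_R(|R|-d)-(2r-d),$$
where $R$ runs over the bounded regions of $J$ and $|R|$ is the total boundary length.

For $P$ every region has $|R|\geq2r$. So $\phi_P\geq1$, unless $H$ has no vertex on $P-B$, in which case $\phi_P=0$. For $D_i$ every region is a face of $D_i$ or has $|R|\geq2r$. So $\phi_i\geq0$, unless $J=D_i$, in which case $\phi_i\geq-2$ and $e\geq f$. If $\phi_P=0$ and $H$ has an edge inside $B_i$, then $H$ meets $B_i$ at most in the ends of one edge. The region along the rest of $B_i$ then has $|R|>2r$, and $\phi_i\geq1$. In summary,
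\begin{equation}\label{phi}
\phi\geq-C,\qquad\text{and}\qquad\phi\geq1\ \text{ unless }e\geq f.
\end{equation}
Put $t=\phi+C\geq1$. The same formula shows that the regions in the $D_i$ which are not faces of $D_i$ have total boundary length $O(t)$.

Call a face of $D$ \emph{covered} if all of its edges are in $H\cup P$. Glue the covered faces along their common edges outside $P$ to form $M_1$. Glue the other faces along their common edges outside $H\cup P$ to form $M_2$. Capped with holes, these are reduced maps with $tM_1,tM_2=O(t)$, and
$$fM_1=2e/d+O(t),\qquad fM_2=(2r+1)f-fM_1.$$
The type $H$ is recovered from $M_1$ and $O(t)$ marks. By Theorem \ref{count} there are at most $f^{Ct}\zeta^{-2e/d}$ types with given $e$ and $\phi$.

Conversely, given $H$, specify where its vertices meet $P$ and which $O(1)$ cycles of length $d$ in $H\cup P$ are not faces. This determines the covered faces, and so $M_1$. The shape and the embedding are then recovered from $M_2$ and $O(t)$ marks. Therefore $\nu(H)\leq f^{Ct}\zeta^{2e/d-(2r+1)f}$.

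Inserting these bounds and \eqref{weight} in \eqref{rho} gives
$$\rho\leq\sum_{e,\phi}f^{C(\phi+C)}\,n^{-\phi/d}\,(\zeta/z)^{2e/d},$$
summed over $e=O(f)$ and the $\phi$ allowed by \eqref{phi}. For small $\eta$ the terms with $\phi\geq1$ add up to at most $n^{-1/(2d)}$. The others add up to at most $n^C\exp(-n^\eta/d)$. A union bound over the at most $n^{2r}$ labellings of $B$ finishes the proof.
\end{proof}

\begin{lemma}\label{trivial}
If $z\geq(1+n^{-\eta})\zeta$ then $K_d(G)$ is aas simply connected.
\end{lemma}
\begin{proof}
By Spencer's extension theorem \cite{S}, aas every tuple of vertices of $G$ extends to a copy of a given rooted graph, avoiding any given bounded set, provided that every nonempty set of new vertices, with its edges to itself and the roots, has $dv-(d-2)e>0$. For a tree with $e$ edges and $j$ leaves as roots this quantity is $2e-d(j-1)$.

Since $2r>d$, any two vertices are joined by paths of lengths $r$ and $r+1$ avoiding any bounded set of other vertices. By Lemma \ref{fill}, two paths of length $r$ with the same ends are homotopic, since both are homotopic to a third path internally disjoint from them. So two paths of length $r+1$ with the same ends are homotopic if they share their first edge or their last edge.

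Now take any two paths of length $r+1$ from $o$ to $w$. Let $x$ be the second vertex of one and $y$ the next to last vertex of the other. Extend by new vertices $x'$ adjacent to $o$ and $y'$ adjacent to $w$, and by new paths of length $r-1$ from $x$ to $y'$, from $y'$ to $x'$ and from $x'$ to $y$. Subtrees of this extension with $2$, $3$ and $4$ root leaves have at least $r$, $2r$ and $3r-1$ edges. As $2r\geq d+1$, the extension exists. It links the two paths by a chain of paths of length $r+1$ in which consecutive members share a first or a last edge. So they are homotopic.

Fix $o$. For $w\neq o$ let $\alpha_w$ and $\beta_w$ be the classes of the paths from $o$ to $w$ of lengths $r$ and $r+1$, and put $g_w=\beta_w\alpha_w^{-1}$. For an edge $vw$ of $G-o$ we have $g_w=\alpha_v\cdot vw\cdot\alpha_w^{-1}$, and hence $g_v=g_w^{-1}$. Aas every $G-o$ is connected and contains a triangle. On a triangle the three elements equal one element $g$ with $g^2=g^3=1$. So all $g_w$ are trivial, and every cycle avoiding $o$ is null-homotopic. Finally $G$ has diameter at most $r$, so cycles of length at most $2r+1$ normally generate $\pi_1G$, and each of these avoids some $o$.
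\end{proof}

\smallskip\noindent{\it Proof of Theorem \ref{main}:}
Part (3) is Lemma \ref{trivial}. Assume $z\leq(1-n^{-\eta})\zeta$, and note that $G$ is aas connected. Let $\bar\Gamma$ be the quotient of $\Gamma_n$ by the loops in $E_0$. It is a free factor of $\pi_1(K_d(G)/K_d(E_0))$, so it is aas hyperbolic.

For a seed of type (2) or (3) with $T$ connected, $\Theta$ is a component of $E$. Suppose that a loop $\gamma$ in $\Theta$ is trivial in $\Gamma_n$ modulo loops in the other components of $E$. Then some planar surface maps to $K_d(G)$ with one boundary circle going to $\gamma$ and the rest into those components. It gives a sphere in $X$, so Lemma \ref{pi2} shows that
\begin{equation}\label{survive}
[\gamma]=0\quad\text{in }H_1(K_d(\Theta);\Q).
\end{equation}

First let $T$ consist of three paths of length $d+\lceil2/\epsilon\rceil$ with common ends, and use the seed of type (2). Every subgraph of $T$ with an edge has $n^vp^e\geq n^{1+\min(\epsilon,1)}$. By Janson's inequality aas every set of $n/2$ vertices contains a copy of $T$, so $\Theta$ is nonempty. Here $K_d(\Theta)=\Theta$, so by \eqref{survive} the image of $\pi_1\Theta$ in $\bar\Gamma$ maps onto $\Z^2$. Hence $\bar\Gamma$ is not virtually cyclic. This proves the first claim of (2). If $z\to0$ then $E_0$ is aas empty and $\bar\Gamma=\Gamma_n$, which proves (1).

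Finally write $d=d_1+d_2+d_3$ with $1\leq d_i\leq d/2$. Subdivide the edges of the triangular lattice in its three directions into $d_1$, $d_2$ and $d_3$ edges, and let $T$ be the quotient by a fixed sublattice whose nonzero vectors are all long. Then $T$ is a tiling of the torus by $d$-gons. It has girth $d$, and all its $d$-cycles are contractible in the torus, so $\pi_1(K_d(T))=\Z^2$. By Euler's formula every subgraph of $T$ has $dv-(d-2)e\geq0$. If $\liminf z_n>0$, then \eqref{weight} and Janson's inequality show that $G$ contains $T$ with probability bounded away from zero. On that event, \eqref{survive} for the seed of type (3) shows that $\Z^2$ injects into $\Gamma_n$, apart from an event of probability $o(1)$.
\hfill$\square$\medskip

\section{questions}
The exponent $\eta$ obtained here is small, and nothing is proved inside the window. The limit comes from Lemma \ref{sub}, which controls only complexes with at most $n^\beta$ faces.

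\smallskip\noindent{\bf Question:} What are the exact location and width of the window? In particular, is $\pi_1(K_3(n,p))$ aas infinite at $np^3=\frac4{27}$, and is the second order term of the threshold of order $n^{-1/3}$?

\smallskip\noindent{\bf Question:} Does Theorem \ref{main} persist when $d$ grows with $n$, up to the scale $d\asymp\log n$ which corresponds to bounded average degree?

\end{document}
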